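\documentclass{article}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{result}{Result}
\newtheorem{question}{Question}

\newcommand{\adeg}{\widetilde{\deg}}
\newcommand{\tdeg}{\deg_{\pm}}
\newcommand{\ldeg}{\operatorname{ldeg}}
\newcommand{\rk}{\operatorname{rk}_{\pm}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\MAJ}{\mathrm{MAJ}}
\newcommand{\NAND}{\mathrm{NAND}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\THR}{\mathrm{THR}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\W}{\mathcal{W}}

\title{A General Composition Theorem for Threshold Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

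\begin{document}
\maketitle

\begin{abstract}
Approximate degree is now known to be multiplicative under block composition. Threshold degree, its limit as the error tends to $1/2$, is not: gates of threshold degree one can compose into functions of polynomially large threshold degree. We identify the quantity that governs this growth. The \emph{list degree} $\ldeg(f)$ is the least degree of a decision list whose rules output approximating polynomials. We prove that when arbitrary functions are composed, with majority gates of logarithmic arity between them, the threshold degree is at least the product of all their list degrees except the largest, up to a constant per level. With no gates inserted, we show that the iterates $f^k$ of every total or partial Boolean function satisfy
\[
\lim_{k\to\infty}\tdeg(f^k)^{1/k}=\lim_{k\to\infty}\ldeg(f^k)^{1/k}.
\]

As applications, recursive majority on $N$ bits has threshold degree $N^{\log_32-o(1)}$, and the binary NAND tree has threshold degree $N^{1/2-o(1)}$. We obtain the same optimal exponents for their unbounded-error communication complexity.
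\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

The approximate degree $\adeg(f)$ of a Boolean function is the least degree of a real polynomial that stays within $1/3$ of $f$. Letting the error approach $1/2$ gives the \emph{threshold degree} $\tdeg(f)$, the least degree of a polynomial that is positive on the $1$-inputs of $f$ and negative on its $0$-inputs. Threshold degree is a basic tool for studying unbounded-error computation, threshold circuits and distribution-free learning~\cite{MP,KS,RS,BT}. Its lower bounds are stronger than those for approximate degree, and harder to prove, because the polynomial may be arbitrarily large on some inputs and arbitrarily small on others.

Pednekar and Podder~\cite{PP} recently completed the proof that $\adeg(f\circ g)=\Theta(\adeg(f)\adeg(g))$ for all total functions, the upper bound being due to Sherstov~\cite{SheRobust}. In particular, the approximate degree of the $k$-fold composition $f^k$ grows at the rate $\Theta(\adeg(f))$ per level. For threshold degree, Sherstov~\cite{SheHalf} and Lee~\cite{Lee} proved
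\[
\tdeg(f\circ g)\ge\tdeg(f)\tdeg(g),
\]
but this inequality can be very far from tight. It says nothing about formulas built from $\AND$, $\OR$ and majority gates, each of which has threshold degree one. This leaves the following question.

\begin{question}\label{q}
Which property of a function determines how much it contributes to the threshold degree of a composition? In particular, at what rate does $\tdeg(f^k)$ grow?
\end{question}

Earlier work answers this for particular outer functions. Minsky and Papert~\cite{MP} showed that $\OR_n\circ\AND_{n^2}$ has threshold degree $\Omega(n)$. Sherstov~\cite{SheHalf} described the threshold degree of a conjunction of two functions in terms of rational approximation. Bouland et al.~\cite{BCHTV} showed that a large gapped majority on top of any function turns its approximate degree into threshold degree. The work closest to ours is Sherstov's~\cite{SheMP}, which proves the bound $\Omega(N^{(k-1)/(2k-1)})$ for a depth-$k$ read-once formula of NOR gates. Its induction uses a dual object with two degree parameters, and it relies on the one-sided structure and polynomial fan-in of those gates. Simulating that formula inside a binary NAND tree squares the number of leaves. Sherstov and Wu~\cite{SW} later reached $N^{1-\epsilon}$ for constant-depth circuits, by alternating composition with a compression of the input.

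Growth rates under iteration have been studied for several other measures~\cite{GSS}. They have been characterized for bounded-error quantum~\cite{Rei}, zero-error randomized~\cite{AB} and exact quantum~\cite{CKMPS26} query complexity. We know of no such characterization for threshold degree, and of no earlier determination of the rate for $\MAJ_3$ or $\NAND_2$.

We answer Question~\ref{q} for arbitrary functions. There are two elementary ways to sign-represent a function: approximate it, or write it as a decision list. They can be combined. Take a list of rules ``if the conjunction $w$ holds, output $p(x)$'', and require that the first applicable rule outputs a value within $1/3$ of $f(x)$. The least possible maximum of $|w|+\deg p$ over the rules is the \emph{list degree} $\ldeg(f)$. It satisfies
\[
\tdeg(f)\le\ldeg(f)\le\min\{\adeg(f),\,C_0(f),\,C_1(f)\},
\]
where $C_b$ denotes $b$-certificate complexity. The first inequality can be far from tight, since $\MAJ_n$ has list degree $\Theta(n)$. Our first result says that in a composition this gap is paid only once.

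\begin{result}[Theorem~\ref{thm:comp}]\label{res:comp}
There is a constant $c>0$ such that, for all nonconstant total or partial functions $f_1,\dots,f_k$ on at most $n$ bits and a suitable $t=O(\log 2n)$,
\[
\tdeg(f_1\circ\MAJ_t\circ f_2\circ\cdots\circ\MAJ_t\circ f_k)\ \ge\ c^{k-1}\,\frac{\prod_i\ldeg(f_i)}{\max_i\ldeg(f_i)}.
\]
\end{result}

For iterated functions the majority gates can be removed, and the bound gives the exact growth rate. Thus, up to a factor $2^{o(k)}$, no sign-representation of an iterated function beats the elementary ones.

\begin{result}[Theorem~\ref{thm:limit}]
For every nonconstant total or partial Boolean function $f$, the limits below exist and
\[
\lim_{k\to\infty}\tdeg(f^k)^{1/k}=\lim_{k\to\infty}\ldeg(f^k)^{1/k}.
\]
\end{result}

List degree has a max--min formula in terms of ordinary approximate degree (Lemma~\ref{lem:minmax}). Bounded-error methods therefore suffice to prove these threshold degree bounds. We carry this out for all symmetric threshold gates and NAND gates, and we also extend the argument to sign-rank.

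\begin{result}[Theorem~\ref{thm:trees} and Corollary~\ref{cor:rank}]
Recursive majority of three on $N$ bits has threshold degree $N^{\log_32-o(1)}$, and the binary NAND tree on $N$ bits has threshold degree $N^{1/2-o(1)}$. Under suitable partitions of the variables, their sign-ranks are $2^{N^{\log_32-o(1)}}$ and $2^{N^{1/2-o(1)}}$.
\end{result}

These functions have approximate degree $\Theta(N^{\log_32})$ and $\Theta(\sqrt N)$~\cite{ABKRT,CKMPS24}, so unbounded error saves only a factor $N^{o(1)}$. We do not determine whether this factor is constant, or whether the majority gates in Result~\ref{res:comp} are needed.

\subsection{Overview of Proof Techniques}

\subsubsection{Proof Techniques for Composition of Threshold Degree}

A dual witness for approximate degree $D$ can be written as $\psi_1-\psi_0$. Here $\psi_b$ is a signed measure of mass one on the $b$-inputs, with a small negative part. It would witness threshold degree $D$ if there were no negative part. We ask for something intermediate: the negative part of $\psi_b$ must be covered by $\epsilon\alpha_b$, for a distribution $\alpha_b$ on the $b$-inputs that polynomials of a smaller degree $d$ cannot tell from $\psi_b$. Such an object witnesses threshold degree $d$. The idea of carrying two degrees through an induction comes from Sherstov's dual pairs~\cite{SheMP}. As in~\cite{PP}, we use measures supported entirely on one output value.

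The main step composes such a witness with an arbitrary outer function of list degree about $r$, and multiplies \emph{both} degrees by about $r$ as long as $rd\le D$. Call a block \emph{hidden} if it is drawn from some $\psi_b$, and \emph{exposed} if it is drawn from some $\alpha_b$. A polynomial of degree below $\min\{rd,D\}$ does not see the values of the hidden blocks, and it sees the exposed blocks only in groups of fewer than $r$. Hiding every block would make the two output values indistinguishable. However, $\psi_b$ is not a distribution, and making it nonnegative exposes each block at rate $\epsilon$.

We therefore expose blocks deliberately, at a rate $\eta$ with $\epsilon\ll\eta\ll1/n$. The max--min formula for list degree says that the outer function keeps large approximate degree, on a suitable set of inputs, whichever small set of its values is exposed. This gives one dual witness for each exposed set, and their weighted sum achieves the larger degree. The accidental exposures are now a small perturbation of the deliberate ones. We cancel them exactly by solving a linear system that is close to the identity in a weighted norm.

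This step needs $\epsilon=O(1/n^2)$. Following~\cite{CKMPS24}, we reduce the error with a small inserted majority, and for iterated functions we replace the majority by a few levels of the function itself.

\subsubsection{Proof Technique for Sign-Rank}

As in~\cite{RS}, we need a dual witness that gives every input noticeable weight. The main step produces a witness with the low-degree moments of a product distribution. We use the reproducing kernel of that distribution to move a little weight to every input without changing these moments. Related redistribution arguments appear in~\cite{RS,SW}.

\section{Preliminaries}

\subsection{Notations}

A function $f$ on $n$ bits maps a set $\Dom(f)\subseteq\{0,1\}^n$ to $\{0,1\}$, and is \emph{total} if this set is the whole cube. The composition $f\circ g$ applies $g$ to $n$ disjoint blocks and $f$ to the results, and is defined when all these values are. We write $f^k$ for the $k$-fold composition. Polynomials approximating or sign-representing $f$ are unconstrained outside $\Dom(f)$. The function $\THR_n^t$ is $1$ when at least $t$ of its $n$ inputs are $1$, and $\MAJ_{2m-1}=\THR_{2m-1}^m$.

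We identify a conjunction $w$ with its set of literals, and a point $z$ with the set of $n$ literals it satisfies. So $|w|$ is the width of $w$, and $z$ satisfies $w$ exactly when $w\subseteq z$. For $X\subseteq\{0,1\}^n$, let $X_w=\{z\in X:w\subseteq z\}$.

A \emph{measure} is a real function $\mu$ on a cube, possibly taking negative values. We write $\mu=\mu^+-\mu^-$ for its positive and negative parts, and $\mu(P)=\sum_x\mu(x)P(x)$. Its \emph{mass} is $\mu(1)$. For real $d>0$, we write $\mu\equiv_d\mu'$ if $\mu(P)=\mu'(P)$ for every polynomial $P$ of degree less than $d$.

\subsection{Definitions}

\begin{definition}[List degree]
The list degree $\ldeg(f)$ is the least $L$ for which there are conjunctions $w_1,\dots,w_m$ and real polynomials $p_1,\dots,p_m$, with $|w_j|+\deg p_j\le L$ for all $j$, such that the following holds. Every $x\in\Dom(f)$ satisfies some $w_j$, and $|p_j(x)-f(x)|\le1/3$ for the first such $j$.
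\end{definition}

\begin{definition}[Hard sets]
For nonempty $X\subseteq\Dom(f)$, let
\[
\ell_X(f)=\min_{w:\,X_w\ne\emptyset}\bigl(|w|+\adeg(f|_{X_w})\bigr).
\]
If $f$ is total and $X$ is the whole cube, we write $\ell(f)$. For an integer $r\ge1$, the set $X$ is \emph{$r$-hard} for $f$ if $\adeg(f|_{X_w})\ge r$ whenever $|w|<r$ and $X_w\ne\emptyset$.
\end{definition}

If $\ell_X(f)\ge1$, then $X$ is $\lceil\ell_X(f)/2\rceil$-hard.

\begin{definition}[Witness]
Let $0<d\le D$ and $\epsilon\ge0$. A \emph{$(d,D,\epsilon)$-witness} for $h$ consists of measures $\psi_0,\psi_1$ of mass one and probability distributions $\alpha_0,\alpha_1$, with $\psi_b$ and $\alpha_b$ supported on $h^{-1}(b)$, such that
\[
\psi_0\equiv_D\psi_1,\qquad \alpha_b\equiv_d\psi_b,\qquad \psi_b+\epsilon\alpha_b\ge0\qquad(b=0,1).
\]
We call $\epsilon$ its \emph{error}.
\end{definition}

A witness remains one if we increase $\epsilon$, or decrease $d$ and $D$ while keeping $0<d\le D$. The identity function on one bit has a $(1,1,0)$-witness made of point masses.

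\subsection{Basic Lemmas}

Lemmas~\ref{lem:minmax} and~\ref{lem:dual} are proved in Appendix~\ref{app:basic}. The first is the usual greedy argument for decision lists~\cite{Riv}, and the second restates the usual dual witness.

\begin{lemma}[Max--min formula]\label{lem:minmax}
For every $f$, we have $\tdeg(f)\le\ldeg(f)=\max_X\ell_X(f)$.
\end{lemma}

\begin{lemma}[Dual witness]\label{lem:dual}
For each $\delta\in(0,1]$ there is $c_\delta\in(0,1/2]$ with the following property. If $\adeg(f)\ge r\ge1$ and $s=\max\{1,c_\delta r\}$, then there are measures $\phi_0\equiv_s\phi_1$ of mass one such that $\phi_b$ is supported on $f^{-1}(b)$ and $\phi_b^-$ has mass at most $\delta$.
\end{lemma}

\begin{fact}\label{fact:thr}
If $h$ has a $(d,D,\epsilon)$-witness, then $\tdeg(h)\ge d$.
\end{fact}
\begin{proof}
We have $\alpha_0\equiv_d\psi_0\equiv_d\psi_1\equiv_d\alpha_1$, while any sign-representation $P$ has $\alpha_0(P)<0<\alpha_1(P)$.
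\end{proof}

\begin{fact}\label{fact:prod}
If $\mu_i\equiv_d\mu_i'$ for all $i$, then $\bigotimes_i\mu_i\equiv_d\bigotimes_i\mu_i'$. If $\mu_i\equiv_d0$ for at least $r$ indices $i$, then $\bigotimes_i\mu_i\equiv_{rd}0$.
\end{fact}
\begin{proof}
A monomial factors over the blocks. If its degree is below $d$, so is the degree of every factor. If its degree is below $rd$, then among any $r$ factors one has degree below $d$.
\end{proof}

The following measures are used throughout. Given a witness for $h$, a point $z\in\{0,1\}^n$, a conjunction $w\subseteq z$ and $\theta\ge0$, put
\begin{equation}\label{eq:pi}
\pi^\theta_{w,z}=\bigotimes_{i=1}^n\mu_i,\qquad
\mu_i=\begin{cases}\alpha_{z_i}&\text{if variable $i$ occurs in $w$},\\ \psi_{z_i}+\theta\alpha_{z_i}&\text{otherwise}.\end{cases}
\end{equation}
This measure is supported on inputs whose blocks have $h$-values $z_1,\dots,z_n$. It is nonnegative when $\theta\ge\epsilon$.

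\section{Warm up: Reducing the Error of a Witness}

We begin with two compositions that keep both degrees and reduce the error.

\subsection{Majority as the Outer Function}

\begin{lemma}\label{lem:maj}
If $h$ has a $(d,D,1/2)$-witness and $t$ is odd, then $\MAJ_t\circ h$ has a $(d,D,2e^{-t/8})$-witness.
\end{lemma}
\begin{proof}
The measure $\nu_b=(2\psi_b+\alpha_b)/3$ is a distribution on $h^{-1}(b)$. Let
\[
\mu_b=\tfrac34\nu_b+\tfrac14\alpha_{1-b}=\tfrac12\psi_b+\tfrac14(\alpha_0+\alpha_1),
\]
so that $\mu_0^{\otimes t}\equiv_D\mu_1^{\otimes t}$. Expand the tensor power and group its terms by the value of the majority:
\[
\mu_b^{\otimes t}=(1-p)\nu_b'+p\,\alpha'_{1-b}.
\]
Here $\nu'_b$ and $\alpha'_b$ are distributions on the $b$-inputs of $\MAJ_t\circ h$, and $p=\Pr[\mathrm{Bin}(t,1/4)>t/2]\le\min\{1/4,e^{-t/8}\}$. Each of these four distributions is a mixture of products of $\nu_0,\nu_1,\alpha_0,\alpha_1$, so each is $\equiv_d\psi_0^{\otimes t}$.

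Set $\psi_b'=((1-p)\nu'_b-p\alpha_b')/(1-2p)$. Then $\psi'_1-\psi'_0$ is a multiple of $\mu_1^{\otimes t}-\mu_0^{\otimes t}$, and $\psi_b',\alpha_b'$ form a witness with error $p/(1-2p)\le2e^{-t/8}$.
\end{proof}

\subsection{Any Outer Function of List Degree at Least Two}

The next proof is the simplest case of deliberate exposure: one block is exposed at a time.

\begin{lemma}\label{lem:square}
Let $a$ be a function on $n$ bits with $\ldeg(a)\ge2$. If $h$ has a $(d,D,\epsilon)$-witness $\psi_b,\alpha_b$ with $0<\epsilon\le1/(2n)$, then $a\circ h$ has a $(d,D,8n^2\epsilon^2)$-witness $\psi_b',\alpha_b'$ with $\psi'_0\equiv_d\psi_0^{\otimes n}$.
\end{lemma}
\begin{proof}
Choose $X$ with $\ell_X(a)\ge2$, and let $\mathcal L$ be the set of literals satisfied by some point of $X$. Then $a$ takes both values on $X$ and on $X_{\{\xi\}}$ for each $\xi\in\mathcal L$. For $b\in\{0,1\}$, choose a $b$-input $z^b\in X$. For each $\xi\in\mathcal L$, choose a $b$-input $z(\xi,b)\in X_{\{\xi\}}$, taking $z^b$ itself if $\xi\in z^b$. Put
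\[
O_b=\pi^0_{\emptyset,z^b}+\epsilon\sum_{\xi\in\mathcal L}\pi^0_{\{\xi\},z(\xi,b)}.
\]
This measure has mass $1+\epsilon|\mathcal L|$ and is supported on the $b$-inputs of $a\circ h$. Since $\psi_0\equiv_D\psi_1$, Fact~\ref{fact:prod} gives $O_0\equiv_DO_1$ term by term.

Write each factor $\psi_c$ as $\bar\psi_c-\epsilon\alpha_c$, where $\bar\psi_c=\psi_c+\epsilon\alpha_c\ge0$, and expand $O_b$ into products of these nonnegative measures. The terms with coefficient $-\epsilon$ are $-\epsilon\pi^\epsilon_{\{\xi\},z^b}$ for $\xi\in z^b$. They cancel against leading terms of the sum over $\mathcal L$. The terms whose coefficient is $\pm\epsilon^j$ with $j\ge2$ have total absolute coefficient at most
\[
\bigl((1+\epsilon)^n-1-n\epsilon\bigr)+2n\epsilon\bigl((1+\epsilon)^n-1\bigr)\le4n^2\epsilon^2.
\]
Let $E_b$ be their sum with all signs made positive, which is nonzero because $n\ge2$. Then $O_b+E_b\ge0$. Each product has mass at most $(1+\epsilon)^n<2$, so $E_b$ has mass at most $8n^2\epsilon^2$.

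Normalize $O_b$ and $E_b$ to mass one to obtain $\psi_b'$ and $\alpha_b'$. Every product above, once normalized, is $\equiv_d\psi_0^{\otimes n}$. Hence so are $\psi'_b$ and $\alpha'_b$.
\end{proof}

\section{Lower Bounds for Arbitrary Boolean Functions}

\begin{theorem}[Composition of witnesses]\label{thm:step}
Let $f$ be a function on $n$ bits with an $r$-hard set $X$. Let $\delta\in(0,1]$ and $s=\max\{1,c_\delta r\}$. If $h$ has a $(d,D,\epsilon)$-witness with $\epsilon\le\delta/(1000n^2)$, then $f\circ h$ has a
\[
\bigl(\min\{rd,D\},\ sD,\ 2\delta\bigr)\text{-witness}.
\]
\end{theorem}
\begin{proof}
Let $d'=\min\{rd,D\}$ and $\eta=1/(20n)$. Let $\W$ be the set of conjunctions $w$ with $|w|<r$ and $X_w\ne\emptyset$.

\medskip\noindent\emph{Step 1: what polynomials of degree below $d'$ see.}
Put $\beta_b=\alpha_b-\psi_b$, so that $\beta_b\equiv_d0$. For a conjunction $u$, let $\Lambda_u$ be the product measure whose $i$th factor is $\beta_b$ if $u$ sets variable $i$ to $b$, and $\psi_0$ if $u$ leaves it free. By Fact~\ref{fact:prod}, $\Lambda_u\equiv_{d'}0$ when $|u|\ge r$. Say that a measure $\mu$ has \emph{profile} $y\in\mathbb R^{\W}$ if
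\[
\mu\equiv_{d'}\sum_{u\in\W}y(u)\Lambda_u.
\]
Its mass is then $y(\emptyset)$. We do not need profiles to be unique.

Let $w\in\W$ and $z\in X_w$. The factors of $\pi^\theta_{w,z}$ are $\psi_{z_i}+\beta_{z_i}$ and $(1+\theta)\psi_{z_i}+\theta\beta_{z_i}$. Expand the product, and replace each factor $\psi_1$ by $\psi_0$, which is allowed since $d'\le D$. This shows that $\pi^\theta_{w,z}$ has profile
\[
p^\theta_{w,z}(u)=\mathbf 1[u\subseteq z]\;\theta^{|u\setminus w|}(1+\theta)^{n-|u\cup w|},
\]
where $0^0=1$. Define the $\W\times\W$ matrix $K_\theta(u,w)=(1+\theta)^n\theta^{|u\setminus w|}$. In particular $K_0(u,w)=\mathbf 1[u\subseteq w]$. The profile is nondecreasing in $\theta$, and
\begin{equation}\label{eq:sandwich}
K_0(u,w)=p^0_{w,z}(u)\le p^\theta_{w,z}(u)\le K_\theta(u,w).
\end{equation}

\medskip\noindent\emph{Step 2: these matrices are close to the identity.}
Let $v(u)=\eta^{|u|}$, and give $\mathbb R^{\W}$ the norm $\|y\|=\max_u|y(u)|/v(u)$. An entrywise nonnegative matrix $M$ has operator norm $\|Mv\|$. We claim that
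\begin{equation}\label{eq:norms}
\|K_0-I\|\le0.11,\qquad\|K_\theta-K_0\|\le0.05\,\delta\quad(0\le\theta\le2\epsilon).
\end{equation}
Both matrices are nonnegative, so we may bound their weighted row sums by letting $w$ range over all subsets of the $2n$ literals. For the first matrix this gives $(1+\eta)^{2n}-1\le e^{0.1}-1<0.11$. For the second it gives
\begin{align*}
\sum_w(K_\theta-K_0)(u,w)\,\eta^{|w|}
&\le(1+\eta)^{2n-|u|}\bigl((1+\theta)^n(\eta+\theta)^{|u|}-\eta^{|u|}\bigr)\\
&\le e^{0.1}\bigl(e^{21n^2\theta}-1\bigr)v(u).
\end{align*}
This is at most $0.05\,\delta\,v(u)$ because $21n^2\theta\le0.042\,\delta$.

\medskip\noindent\emph{Step 3: the measures $\psi'_b$.}
Let $c=K_0^{-1}v$. The Neumann series gives $\|c-v\|\le0.11/0.89<0.13$, so $0\le c\le1.13\,v$. For each $w\in\W$, Lemma~\ref{lem:dual} applied to $f|_{X_w}$ gives measures $\phi_{w,0}\equiv_s\phi_{w,1}$ on $X_w$. Define
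\[
\psi'_b=\sum_{w\in\W}c(w)\sum_{z\in X_w}\phi_{w,b}(z)\,\pi^0_{w,z}.
\]
This measure is supported on the $b$-inputs of $f\circ h$. Its profile is $K_0c=v$, so it has mass one.

To see that $\psi'_0\equiv_{sD}\psi'_1$, fix $w$ and a monomial $P$ of degree below $sD$. On $X_w$, the function $z\mapsto\pi^0_{w,z}(P)$ is a product with one factor for each block. The $i$th factor is constant unless $w$ leaves variable $i$ free and $P$ has degree at least $D$ in block $i$. There are fewer than $s$ such blocks. So the function is a polynomial in $z$ of degree below $s$, on which $\phi_{w,0}$ and $\phi_{w,1}$ agree.

\medskip\noindent\emph{Step 4: covering the negative part.}
Write $\bar\psi=\psi+\epsilon\alpha\ge0$ in each block. The factors outside $w$ of $\pi^0_{w,z}$, $\pi^\epsilon_{w,z}$ and $\pi^{2\epsilon}_{w,z}$ are $\bar\psi-\epsilon\alpha$, $\bar\psi$ and $\bar\psi+\epsilon\alpha$. Expanding shows that $|\pi^0_{w,z}-\pi^\epsilon_{w,z}|\le\pi^{2\epsilon}_{w,z}-\pi^\epsilon_{w,z}$ pointwise. Hence
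\[
-(\pi^{2\epsilon}_{w,z}-\pi^\epsilon_{w,z})\le\pi^0_{w,z}\le\pi^{2\epsilon}_{w,z}.
\]
It follows that the nonnegative measure
\[
E_b=\sum_{w\in\W}c(w)\sum_{z\in X_w}\Bigl(\phi^+_{w,b}(z)\,(\pi^{2\epsilon}_{w,z}-\pi^\epsilon_{w,z})+\phi^-_{w,b}(z)\,\pi^{2\epsilon}_{w,z}\Bigr)
\]
satisfies $\psi'_b+E_b\ge0$. The masses of $\phi^+_{w,b}$ and $\phi^-_{w,b}$ are at most $2$ and $\delta$. By~\eqref{eq:sandwich}, $E_b$ has a profile $y_b$ with
\[
0\le y_b\le2(K_{2\epsilon}-K_0)c+\delta K_{2\epsilon}c=(2+\delta)(K_{2\epsilon}-K_0)c+\delta v\le1.2\,\delta v,
\]
where the last step uses~\eqref{eq:norms}.

\medskip\noindent\emph{Step 5: the distributions $\alpha'_b$.}
It remains to add a nonnegative measure to $E_b$ so that its profile becomes exactly $2\delta v$. For each $w\in\W$ choose a $b$-input $z(w)\in X_w$ of $f$, which exists because $X$ is $r$-hard. Let $T$ be the matrix whose column $w$ is $p^\epsilon_{w,z(w)}$. Then $I\le T\le K_\epsilon$ entrywise, so $\|T-I\|\le0.16$.

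Put $y=2\delta v-y_b$ and $q=T^{-1}y$. We have $0.8\,\delta v\le y\le2\delta v$, and
\[
\|q-y\|\le\frac{0.16}{0.84}\cdot2\delta<0.4\,\delta.
\]
Therefore $q\ge0$. Define
\[
\alpha'_b=\frac1{2\delta}\Bigl(E_b+\sum_{w\in\W}q(w)\,\pi^\epsilon_{w,z(w)}\Bigr).
\]
This measure is nonnegative, is supported on the $b$-inputs of $f\circ h$, and has profile $v$. So it is a distribution with $\alpha'_b\equiv_{d'}\psi'_b$. Finally, $\psi'_b+2\delta\alpha'_b\ge\psi'_b+E_b\ge0$.
\end{proof}

\begin{theorem}[Composition Theorem]\label{thm:comp}
There is an absolute constant $c>0$ such that the following holds. Let $f_1,\dots,f_k$ be nonconstant total or partial functions on at most $n$ bits, and let $t\ge8\ln(8000n^2)$ be odd. Then
\[
\tdeg(f_1\circ\MAJ_t\circ f_2\circ\cdots\circ\MAJ_t\circ f_k)\ge c^{k-1}\,\frac{\prod_i\ldeg(f_i)}{\max_i\ldeg(f_i)}.
\]
\end{theorem}
\begin{proof}
Take $\delta=1/4$. By Lemma~\ref{lem:minmax}, $f_i$ has an $r_i$-hard set with $r_i=\lceil\ldeg(f_i)/2\rceil$. Let $s_i=\max\{1,c_\delta r_i\}\le r_i$, let $S=\max_is_i$, and let $D_i=s_is_{i+1}\cdots s_k$, with $D_{k+1}=1$. We show by downward induction that $f_i\circ\MAJ_t\circ\cdots\circ f_k$ has a $(D_i/S,D_i,1/2)$-witness.

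The function below $f_i$ has a $(D_{i+1}/S,D_{i+1},\epsilon)$-witness with $\epsilon\le1/(4000n^2)$. For $i=k$ that function is the identity. For $i<k$ this follows from the induction hypothesis and Lemma~\ref{lem:maj}. Theorem~\ref{thm:step} completes the induction, because
\[
\min\{r_iD_{i+1}/S,\ D_{i+1}\}\ge s_iD_{i+1}/S=D_i/S.
\]

By Fact~\ref{fact:thr}, the threshold degree is at least $D_1/S$. This is the product of all the $s_i$ except one that belongs to a function of largest list degree. The theorem follows with $c=c_{1/4}/2$.
\end{proof}

\begin{theorem}[Growth rate]\label{thm:limit}
For every nonconstant total or partial $f$ there is a constant $C$ such that, for all $k\ge1$ and $j\ge2$,
\begin{equation}\label{eq:rate}
\tdeg(f^k)\ge\max\{1,\ldeg(f^j)/C\}^{\,k/(j+C\log j)-2}.
\end{equation}
Consequently, $\tdeg(f^k)^{1/k}$ and $\ldeg(f^k)^{1/k}$ converge to the same limit.
\end{theorem}
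\begin{proof}
Let $f$ have $n$ inputs. All iterates are nonconstant, so $1\le\tdeg(f^k)\le\ldeg(f^k)$. If every iterate has list degree one, there is nothing to prove. Otherwise fix $a=f^t$ with $\ldeg(a)\ge2$. Put $n_0=n^t$ and $\delta=1/(32n_0^2)$.

Each application of Lemma~\ref{lem:square} with outer function $a$ squares the quantity $8n_0^2\epsilon$, which equals $1/2$ when $\epsilon=2\delta$. So $q=O(\log j)$ applications reduce the error from $2\delta$ to at most $\delta/(2000n^{2j})$. Let $r=\lceil\ldeg(f^j)/2\rceil$ and $s=\max\{1,c_\delta r\}\le r$. By Theorem~\ref{thm:step}, the \emph{round}
\[
h\longmapsto f^j\circ a^q\circ h=f^{j+tq}\circ h
\]
turns a $(d,D,2\delta)$-witness into a $(\min\{rd,D\},sD,2\delta)$-witness. Starting from the identity, $i\ge1$ rounds give an $(s^{i-1},s^i,2\delta)$-witness for $f^{i(j+tq)}$.

The sequence $\tdeg(f^k)$ is nondecreasing. Indeed, fix inputs $x^0,x^1$ with $f(x^b)=b$. Substituting $(1-z_i)x^0+z_ix^1$ for the $i$th block turns a sign-representation of $f^k\circ f$ into one of $f^k$ without raising the degree. Taking $i=\lfloor k/(j+tq)\rfloor$ and applying Fact~\ref{fact:thr} now proves~\eqref{eq:rate}.

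Letting $k\to\infty$ and then $j\to\infty$ gives
\[
\liminf_k\tdeg(f^k)^{1/k}\ge\limsup_j\ldeg(f^j)^{1/j}.
\]
Together with $\tdeg\le\ldeg$, this proves the last statement.
\end{proof}

\section{Threshold Gates and NAND Trees}

To apply Theorem~\ref{thm:limit}, it suffices to show that approximate degree survives the fixing of a limited number of variables. The next lemma is proved in Appendix~\ref{app:trees}.

\begin{lemma}\label{lem:trees}
For all $m\ge2$ and $k\ge1$, we have $\ell(\MAJ_{2m-1}^k)=\Omega(m^k)$ and $\ell(\NAND_m^k)=\Omega(m^{\lfloor k/2\rfloor})$, with absolute constants.
\end{lemma}

\begin{theorem}\label{thm:trees}
Let either $f=\THR_n^t$ and $\rho=\min\{t,n-t+1\}$, where $1\le t\le n$, or $f=\NAND_m$ and $\rho=\sqrt m$, where $m\ge2$. Then, as $k\to\infty$,
\[
\rho^{\,k-O(\sqrt{k\log k})}\le\tdeg(f^k)\le\rho^k.
\]
\end{theorem}
\begin{proof}
For the threshold gate, $C_1(f^k)=t^k$ and $C_0(f^k)=(n-t+1)^k$. For the NAND gate, $C_0(f^k)C_1(f^k)=m^k$. The upper bound follows from $\tdeg\le\min\{C_0,C_1\}$.

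For majority and NAND gates, Lemmas~\ref{lem:minmax} and~\ref{lem:trees} give $\ldeg(f^j)\ge\rho^{j-O(1)}$. By~\eqref{eq:rate},
\[
\log_\rho\tdeg(f^k)\ge(j-O(1))\Bigl(\frac{k}{j+C\log j}-2\Bigr)\ge k-O\Bigl(j+\frac{k\log j}{j}\Bigr).
\]
Take $j=\lceil\sqrt{k\log k}\rceil$. For any other threshold gate, the case $\rho=1$ is trivial, and otherwise $\MAJ_{2\rho-1}^k$ is a restriction of $f^k$.
\end{proof}

\section{Lower Bounds for Sign-Rank}

The sign-rank $\rk(F)$ of a two-party function is the least rank of a real matrix that is positive where $F=1$ and negative where $F=0$. Its logarithm equals unbounded-error communication complexity up to an additive constant~\cite{PS}. Let $\IP_b$ be the inner product modulo two of Alice's and Bob's $b$-bit strings.

\begin{fact}[Forster et al.~\cite{FKLMSS}]\label{fact:forster}
Let $M$ be a real $R\times R$ matrix with no zero entry. Every matrix with the same sign pattern has rank at least $R\cdot\min_{x,y}|M_{xy}|/\|M\|$, where $\|M\|$ is the spectral norm.
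\end{fact}

For $B\ge1$, call a distribution $\sigma$ on a cube \emph{$B$-regular} if $\|P\|_\infty^2\le B^{\deg P}\sigma(P^2)$ for every nonzero polynomial $P$ on that cube. Call a $(d,D,\epsilon)$-witness $B$-regular if $\psi_0\equiv_d\sigma$ for some $B$-regular $\sigma$. Write $U$ for the uniform distribution. The next two lemmas are proved in Appendix~\ref{app:rank}.

\begin{lemma}\label{lem:regular}
If $\sigma$ is $B$-regular, then $\sigma^{\otimes n}$ is $(n+1)B$-regular. Moreover, for $0<\eta\le1$, every distribution $\sigma'\ge\eta\sigma$ is $(B/\eta)$-regular.
\end{lemma}

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $h$ be a total function on $m$ bits with a $B$-regular $(d,D,\epsilon)$-witness. Then $h$ has a $(d/2,D,2\epsilon)$-witness in which $\alpha_0+\alpha_1\ge\frac12B^{-d/2}U$ and $(\alpha_0+\alpha_1)/2$ is $8(m+1)B$-regular.
\end{lemma}

\begin{theorem}\label{thm:rank}
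Let $f$ be total, and suppose that $\rho=\limsup_j\ell(f^j)^{1/j}>1$. Then there is $b=O(k^2)$ such that
\[
\log_2\rk(f^k\circ\IP_b)\ge\rho^{\,k-o(k)}.
\]
\end{theorem}
\begin{proof}
First consider Theorem~\ref{thm:step} when $X$ is the whole cube. Then $\W$ contains every consistent conjunction of width below $r$. Since $\psi'_0$ has profile $v$,
\begin{equation}\label{eq:product}
\psi'_0\equiv_{d'}(\psi_0+\eta\beta_0+\eta\beta_1)^{\otimes n}\equiv_{d'}\sigma^{\otimes n},\qquad\text{where }\sigma=(1-2\eta)\psi_0+\eta(\alpha_0+\alpha_1).
\end{equation}
As $\epsilon\le\eta/2$, the measure $\sigma$ is a distribution with $\sigma\ge\eta(\alpha_0+\alpha_1)/2$.

Now repeat the rounds from the proof of Theorem~\ref{thm:limit}, with two changes. Take $X$ to be the whole cube and $r=\lceil\ell(f^j)/2\rceil$, choosing $j$ so that $s=c_\delta r\ge1$. Also apply Lemma~\ref{lem:smooth} just before each use of Theorem~\ref{thm:step}. The choice of $q$ leaves room for the doubled error. Since $s\le r/2$, halving $d$ does no harm either, and $i$ rounds still give an $(s^{i-1},s^i,2\delta)$-witness. Take $i=\lfloor k/(j+tq)\rfloor$, and call the resulting function $h$. Up to negation, $h$ is a restriction of $f^k$.

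Let $N$ be the number of inputs of $f^k$. The initial witness is $2$-regular, using the uniform distribution on one bit. By Lemma~\ref{lem:regular}, each use of Lemma~\ref{lem:square} multiplies the regularity parameter by at most $2N$. By Lemmas~\ref{lem:regular} and~\ref{lem:smooth} and by~\eqref{eq:product}, smoothing followed by Theorem~\ref{thm:step} multiplies it by at most $640N^3$. There are at most $k$ of these operations. So the final witness is $B$-regular for $B=2(640N^3)^k$, a value that does not depend on $j$.

Put $e=s^{i-1}/2$. One more use of Lemma~\ref{lem:smooth} gives distributions $\alpha_0\equiv_e\alpha_1$ on the $0$-inputs and $1$-inputs of $h$, with $\alpha_0+\alpha_1\ge\frac12B^{-e}U$. Let $m\le N$ be the number of inputs of $h$, and put $\omega=2^m(\alpha_1-\alpha_0)$. Then $\omega$ sign-represents $h$, and $|\omega|\ge\frac12B^{-e}$ everywhere. Its Fourier coefficients satisfy $|\widehat\omega(S)|\le2$, and they vanish for $|S|<e$.

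Choose $b=O(k^2)$ with $2^{b/2}\ge2BN$, and let $M$ be the $2^{bm}\times2^{bm}$ matrix of $\omega\circ\IP_b$. The character indexed by $S$ gives a tensor product of $|S|$ Hadamard matrices and $m-|S|$ all-ones matrices. Hence
\[
2^{-bm}\|M\|\le2\sum_{|S|\ge e}2^{-b|S|/2}\le2\sum_{u\ge e}(2B)^{-u}\le4(2B)^{-e}.
\]
Fact~\ref{fact:forster} gives $\rk(f^k\circ\IP_b)\ge2^e/8$. Therefore
\[
\liminf_k\bigl(\log_2\rk(f^k\circ\IP_b)\bigr)^{1/k}\ge s^{1/(j+tq)},
\]
and the right side tends to $\rho$ along a suitable sequence of $j$.
\end{proof}

\begin{corollary}\label{cor:rank}
Let $m\ge2$, and let $(f,\rho)$ be $(\MAJ_{2m-1},m)$ or $(\NAND_m,\sqrt m)$. The variables of $f^k$ can be divided between two parties so that $\rk(f^k)\ge2^{\rho^{k-o(k)}}$. Under every division, $\rk(f^k)\le2^{O(k\rho^k)}$.
\end{corollary}
\begin{proof}
The function $\IP_b$ has a formula of fan-in two and depth $O(\log b)$. So for some $t=O(\log b)$, it is computed by $f^t$ with each leaf labelled by a constant or a literal. In $f^{k+t}=f^k\circ f^t$, give Bob the leaves labelled by his literals, and give Alice the rest. The matrix of $f^k\circ\IP_b$ is then obtained by selecting rows and columns. For $b=O(k^2)$ we have $t=O(\log k)$, so Theorem~\ref{thm:rank} and Lemma~\ref{lem:trees} give the lower bound.

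For the upper bound, each monomial is a matrix of rank one, and a sign-representation of degree at most $\rho^k$ has $2^{O(k\rho^k)}$ monomials.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABKRT} S.~Aaronson, S.~Ben-David, R.~Kothari, S.~Rao and A.~Tal. Degree vs.\ approximate degree and quantum implications of Huang's sensitivity theorem. \emph{STOC}, 2021.
\bibitem{AB} B.~Al-Dhalaan and S.~Ben-David. Monte Carlo to Las Vegas for recursively composed functions. arXiv:2601.08073, 2026.
\bibitem{BCHTV} A.~Bouland, L.~Chen, D.~Holden, J.~Thaler and P.~N.~Vasudevan. On the power of statistical zero knowledge. \emph{FOCS}, 2017.
\bibitem{BT} M.~Bun and J.~Thaler. Approximate degree in classical and quantum computing. \emph{Foundations and Trends in Theoretical Computer Science}, 2022.
\bibitem{CKMPS24} S.~Chakraborty, C.~Kayal, R.~Mittal, M.~Paraashar and N.~Saurabh. Approximate degree composition for recursive functions. arXiv:2407.08385, 2024.
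\bibitem{CKMPS26} G.~Chiruvella, C.~Kayal, R.~Mittal, M.~Paraashar and N.~Saurabh. Exact quantum algorithms for composed Boolean functions. arXiv:2611.16412, 2026.
\bibitem{FKLMSS} J.~Forster, M.~Krause, S.~V.~Lokam, R.~Mubarakzjanov, N.~Schmitt and H.~U.~Simon. Relations between communication complexity, linear arrangements, and computational complexity. \emph{FSTTCS}, 2001.
\bibitem{GSS} J.~Gilmer, M.~Saks and S.~Srinivasan. Composition limits and separating examples for some Boolean function complexity measures. arXiv:1306.0630, 2013.
\bibitem{KS} A.~R.~Klivans and R.~A.~Servedio. Learning DNF in time $2^{\tilde O(n^{1/3})}$. \emph{Journal of Computer and System Sciences}, 2004.
\bibitem{Lee} T.~Lee. A note on the sign degree of formulas. arXiv:0909.4607, 2009.
\bibitem{MP} M.~Minsky and S.~Papert. \emph{Perceptrons}. MIT Press, 1969.
\bibitem{PS} R.~Paturi and J.~Simon. Probabilistic communication complexity. \emph{Journal of Computer and System Sciences}, 1986.
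\bibitem{PP} S.~Pednekar and S.~Podder. A general composition theorem for approximate degree. arXiv:2609.30139, 2026.
\bibitem{RS} A.~A.~Razborov and A.~A.~Sherstov. The sign-rank of $\mathrm{AC}^0$. \emph{SIAM Journal on Computing}, 2010.
\bibitem{Rei} B.~W.~Reichardt. Reflections for quantum query algorithms. \emph{SODA}, 2011.
\bibitem{Riv} R.~L.~Rivest. Learning decision lists. \emph{Machine Learning}, 1987.
\bibitem{SheHalf} A.~A.~Sherstov. The intersection of two halfspaces has high threshold degree. arXiv:0910.1862, 2009.
\bibitem{SheRobust} A.~A.~Sherstov. Making polynomials robust to noise. \emph{Theory of Computing}, 2013.
\bibitem{SheMP} A.~A.~Sherstov. Breaking the Minsky--Papert barrier for constant-depth circuits. ECCC TR14-009, 2014.
\bibitem{SW} A.~A.~Sherstov and P.~Wu. Near-optimal lower bounds on the threshold degree and sign-rank of $\mathrm{AC}^0$. arXiv:1901.00988, 2019.
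\end{thebibliography}

\appendix

\section{Proofs of the Basic Lemmas}\label{app:basic}

\begin{proof}[Proof of Lemma~\ref{lem:minmax}]
Take a list $(w_j,p_j)$ attaining $\ldeg(f)$, and regard each $w_j$ as a $0/1$-valued polynomial. For large $K$, the polynomial $\sum_jK^{-j}w_j\,(2p_j-1)$ sign-represents $f$, because the first applicable rule dominates at every point. So $\tdeg(f)\le\ldeg(f)$.

Given a nonempty $X\subseteq\Dom(f)$, let $j$ be the first index with $X_{w_j}\ne\emptyset$. Rule $j$ is the first applicable rule at every point of $X_{w_j}$, so $p_j$ approximates $f$ there. Hence $\ell_X(f)\le\ldeg(f)$.

Conversely, start with $X=\Dom(f)$. Append the rule made of a conjunction $w$ attaining $\ell_X(f)$ and an optimal approximating polynomial on $X_w$. Delete $X_w$ from $X$, and repeat until $X$ is empty. The resulting list has degree at most $\max_X\ell_X(f)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
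Put $\gamma=1/(2+2\delta)$, and let $s'$ be the least degree of a polynomial $p$ within $\gamma$ of $f$ on $\Dom(f)$. Since $f$ is nonconstant and $\gamma<1/2$, we have $s'\ge1$. On $\Dom(f)$, the polynomial $(p+\gamma)/(1+2\gamma)$ takes values in $[0,1]$ and is within $2\gamma/(1+2\gamma)<1/2$ of $f$. Compose it with the probability that a majority of $O_\delta(1)$ independent coins of that bias are heads. This reduces the error to $1/3$, so $s'\ge c_\delta r$ for a suitable $c_\delta\le1/2$. Thus $s'\ge s$.

By linear programming duality (see~\cite{BT}), there is a measure $\phi$ on $\Dom(f)$ with $\|\phi\|_1=1$, $\phi\equiv_{s'}0$ and $a:=\phi(f)>\gamma$. Let $\phi_1$ be the restriction of $\phi/a$ to $f^{-1}(1)$, and let $\phi_0$ be the restriction of $-\phi/a$ to $f^{-1}(0)$. Both have mass one, and $\phi_1-\phi_0\equiv_s0$. Finally,
\[
2+2\phi_0^-(1)+2\phi_1^-(1)=\|\phi_0\|_1+\|\phi_1\|_1=1/a<2+2\delta.\qedhere
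\]
\end{proof}

\section{Proof of the Lemma on Majority and NAND Trees}\label{app:trees}

For a total function $F$, let $A_F$ be the adjacency matrix of the graph that joins neighbouring points of the cube with different values of $F$. Let $\lambda(F)=\|A_F\|$. We use two results of~\cite{ABKRT}. First, $\adeg(F)=\Omega(\lambda(F))$. Second, every read-once formula over $\AND$, $\OR$ and negation with $N$ variables has approximate degree $\Omega(\sqrt N)$. Below, $F|_w$ is the total function obtained by fixing the literals of $w$.

\begin{proof}[Proof of Lemma~\ref{lem:trees}]
\emph{Majority.} Let $F=\MAJ_{2m-1}^k$. It suffices to show that
\[
\lambda(F|_w)\ge m^k-|w|\qquad\text{for every }w.
\]
We use induction on $k$, the case $k=0$ being clear. Let $F_i$ be the restricted subtrees of the root, and let $w_i$ be the part of $w$ in subtree $i$. Suppose that $j_0$ of the $F_i$ are constantly $0$ and $j_1$ are constantly $1$, and put $j=j_0+j_1$. By induction, $|w_i|\ge m^{k-1}$ for each of these subtrees. If $j\ge m$, then $|w|\ge m^k$ and we are done.

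Otherwise $F|_w$ is $\THR_n^t$ applied to the $n=2m-1-j$ nonconstant subtrees, which we number $1,\dots,n$. Here $t=m-j_1$ and $n-t+1=m-j_0$. The graph of $F_i$ is bipartite, so there are unit vectors $v_{i,b}$ supported on $F_i^{-1}(b)$ with $v_{i,0}^{\mathsf T}A_{F_i}v_{i,1}=\lambda(F_i)$. Define the unit vectors
\[
V_a=\binom na^{-1/2}\sum_{\substack{y\in\{0,1\}^n\\ y_1+\dots+y_n=a}}\ \bigotimes_{i=1}^nv_{i,y_i}.
\]
With $\kappa=\sqrt{t(n-t+1)}$, we obtain
\[
\lambda(F|_w)\ge V_{t-1}^{\mathsf T}A_{F|_w}V_t
=\frac{\binom{n-1}{t-1}}{\sqrt{\binom n{t-1}\binom nt}}\sum_{i=1}^n\lambda(F_i)
=\frac\kappa n\sum_{i=1}^n\lambda(F_i).
\]
Since $m-j\le\kappa\le n$, the induction hypothesis shows that this is at least
\[
(m-j)m^{k-1}-\sum_{i=1}^n|w_i|\ge m^k-|w|.
\]

\emph{NAND.} For a nonconstant total $G$, let $c_b(G)$ be the least width of a conjunction that forces $G=b$. A read-once formula $G$ has at least $c_0(G)c_1(G)$ variables. This follows by induction: at an $\AND$ gate, $c_1$ is the sum and $c_0$ is the minimum of the children's values, and $\OR$ gates are dual.

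For $F=\NAND_m^k$, both $c_0(F)$ and $c_1(F)$ are at least $M=m^{\lfloor k/2\rfloor}$. If $|w|<M$, then $F|_w$ is a nonconstant read-once formula with $c_b(F|_w)\ge M-|w|$ for both $b$. It has at least $(M-|w|)^2$ variables, so $\adeg(F|_w)=\Omega(M-|w|)$. Hence $\ell(F)=\Omega(M)$.
\end{proof}

\section{Proofs of the Lemmas on Regular Distributions}\label{app:rank}

A $B$-regular distribution $\sigma$ has full support. Applying Gram--Schmidt in $L^2(\sigma)$ to the monomials, in order of degree, gives an orthonormal basis. Its elements $g$ of degree at most $t$ span the polynomials of degree at most $t$. Put $G_t(x,y)=\sum_{\deg g\le t}g(x)g(y)$. Applying regularity to $G_t(\cdot,y)$ gives $G_t(y,y)^2\le B^tG_t(y,y)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:kernel}
|G_t(x,y)|\le B^t\qquad\text{for all }x,y.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
The products $g_1\otimes\cdots\otimes g_n$ of total degree at most $t$ form an orthonormal basis, in $L^2(\sigma^{\otimes n})$, of the polynomials of degree at most $t$. Group them by the tuple of degrees. By~\eqref{eq:kernel}, their squares sum at any point to at most $\binom{n+t}tB^t\le((n+1)B)^t$. The first claim follows by Cauchy--Schwarz.

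The second claim is trivial for constant $P$. For other $P$, it follows from $\sigma(P^2)\le\sigma'(P^2)/\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $\psi_0\equiv_d\sigma$ with $\sigma$ being $B$-regular. Then $\alpha_b\equiv_d\sigma$ as well. Let $R_y=G_t(\cdot,y)$, where $t$ is the largest integer below $d/2$. For $\deg P<d/2$,
\[
\alpha_b(R_yP)=\sigma(R_yP)=P(y).
\]
So the pointwise product $R_y\alpha_b$ is $\equiv_{d/2}$ the point mass $\mathbf 1_y$. Put $\gamma=\frac12B^{-d/2}$ and
\[
\alpha'_b=\alpha_b+\gamma\,2^{-m}\sum_{y\in h^{-1}(b)}(\mathbf 1_y-R_y\alpha_b).
\]
Then $\alpha'_b\equiv_{d/2}\alpha_b$, and $\alpha'_b$ is supported on $h^{-1}(b)$. By~\eqref{eq:kernel}, it is at least $\alpha_b/2+\gamma U$ on that set. So $\psi_b,\alpha'_b$ form a $(d/2,D,2\epsilon)$-witness with $\alpha'_0+\alpha'_1\ge\gamma U$.

Let $\bar\alpha=(\alpha'_0+\alpha'_1)/2$, and let $P$ have degree $u\ge1$. If $u<d/2$, then $\bar\alpha(P^2)\ge\sigma(P^2)/2$, and so $\|P\|_\infty^2\le2B^u\bar\alpha(P^2)$. If $u\ge d/2$, we use $\bar\alpha\ge\gamma U/2$. By Lemma~\ref{lem:regular}, $U$ is $2(m+1)$-regular, so
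\[
\|P\|_\infty^2\le(2(m+1))^u\cdot4B^{d/2}\,\bar\alpha(P^2)\le(8(m+1)B)^u\,\bar\alpha(P^2).\qedhere
\]
\end{proof}

\end{document}
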